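\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\AAA}{\mathcal A}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\di}{\partial}

\title{Lebesgue measure of real H\'enon Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a real quadratic H\'enon map can have a real Julia set of positive area. This closed nowhere dense set, the boundary in $\R^2$ of the set of points with bounded forward orbit, can fill as large a part of a fixed square as we wish. The orbits in that part converge to a Cantor set which is not Lyapunov stable. The maps are arbitrarily close to the Chebyshev polynomial, although quadratic maps of the interval have no wild attractors.
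\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Can a polynomial map have a nowhere dense Julia set of positive area? For complex quadratic polynomials the answer is yes, by the work of Buff and Ch\'eritat \cite{BC} and of Avila and Lyubich \cite{AL}. In the examples of \cite{AL} the area is held by a \emph{wild attractor}. This is a Cantor set that draws in a set of orbits of positive measure, although orbits escaping to infinity start arbitrarily close to it.

For real quadratic maps the evidence has pointed the other way. Lyubich proved that a quadratic map of the interval has no wild attractor \cite{L}, and those found by Bruin, Keller, Nowicki and van Strien \cite{BKNS} require a critical point of high order. Whether a real quadratic polynomial can have a complex Julia set of positive area is left open in \cite{AL}, where a negative answer is considered plausible. Our goal is to show that real quadratic dynamics does display the phenomenon as soon as there is a second variable.

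\subsection{Real H\'enon maps}

Consider the diffeomorphisms
$$
H=H_{a,b}:\R^2\to\R^2,\qquad H(x,y)=(x^2+a-by,\ x),
$$
with $a$ close to $-2$ and $b>0$ small. Let $K$ be the set of points with bounded forward orbit. If $|x|\ge\max(3,|y|)$, then $|x^2+a-by|\ge2|x|$. Hence every orbit outside $K$ tends to infinity, and $K$ is closed. The \emph{real Julia set} $J$ is the boundary of $K$ in $\R^2$. It is closed, invariant and nowhere dense.

\begin{thm}\label{main}
For every $\eps>0$ there are uncountably many parameters $(a,b)$ with $|a+2|<\eps$ and $0<b<\eps$ that have the following property. There is an invariant Cantor set $\AAA\subset J$ on which $H_{a,b}$ is conjugate to an adding machine, and
$$
\area\{z\in J\cap[-1,1]^2:\ \omega(z)=\AAA\}>4-\eps .
$$
In particular, for $\eps<4$ the real Julia set has positive area.
\end{thm}

An adding machine is uniquely ergodic, so all these orbits have the same statistics. Since $\AAA\subset J$, we obtain:

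\begin{cor}
There is a real quadratic H\'enon map with a physical measure whose support is a minimal Cantor set that is not Lyapunov stable. A part of its basin of positive area lies in the boundary of the basin of infinity.
\end{cor}

\subsection{What do the examples tell us?}

\subsubsection{The area problem}
Further complex Julia sets of positive area have been obtained in \cite{DL,QQ}. For real parameters, the period doubling map \cite{DS} and the quartic Fibonacci map \cite{Z} were shown by computer to have Julia sets of zero area. To our knowledge, Theorem \ref{main} gives the first real H\'enon map whose basin boundary has positive area. Note that $J$ is not the real slice of the complex forward Julia set: that slice contains the whole basin of any strange attractor.

\subsubsection{Attractors in the H\'enon family}
The adding machines of the usual renormalization theory \cite{CLM,H} are surrounded by trapping regions at all scales. The basins of the Benedicks--Carleson attractors \cite{BeC,BV} are open, and so are the wandering domains of \cite{CV,BB}. In our examples there is a leak at every scale, and the measure that we find is carried by a nowhere dense set.

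\subsubsection{The second dimension}
By \cite{L}, these attractors cannot be inherited from wild attractors of the limiting family $b=0$. The construction uses the fact that a H\'enon map has many folds, where a quadratic polynomial has only one.

\subsubsection{What is not proved}
The question from \cite{AL} on real polynomials in one variable remains open. Also, we do not describe the part of $K$ left over in Theorem \ref{main}. It may contain sinks or wandering domains. So we do not claim that the \emph{entire} basin of $\AAA$ is meager, which is often included in the definition of a wild attractor.

\subsection{Strategy}

As in \cite{AL}, we compare the probability of landing in the next renormalization domain with the probability of escaping. As in \cite{BC}, we lose a summable amount of area along the way.

The critical value of $T(x)=x^2-2$ is an endpoint of its invariant interval. Moving it outward by $\de$ opens a hole of size $\sqrt\de$. Moving it inward by a suitable $\de$ creates a renormalization window of size about $\de$. A single critical value cannot do both.

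A nearby H\'enon map with Jacobian $\beta$ has a Cantor set of folds \cite{BeC}. They form two clusters, about $\beta$ apart and of width $O(\beta^2)$. We let the outer cluster stick out by $\beta^{2.5}$, which opens a hole of size $\beta^{1.25}$. The inner cluster is then inside by about $\beta$, and we use it to make a window of size $\beta^{1+o(1)}$. The window is much larger than the hole. Moreover, the return map to the window again has two clusters of folds, so the step can be repeated.

There are two difficulties. First, each step imposes two conditions, and there are only two parameters. We meet the new conditions by choosing the combinatorics of the window and using the great sensitivity of the renormalized Jacobian to $b$. (For related uses of $b$, see \cite{HLM,BMP}.) Second, the orbits of almost all the folds remain uncontrolled. We discard tiny neighborhoods of the folds and treat the rest by a growth lemma with homogeneity strips, a method that comes from dispersing billiards \cite{CM}.

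In \S\ref{HL} we describe orbit segments by their two endpoints, in the manner of \cite{PY}. Renormalization near $T$ is set up in \S\ref{ren}; compare \cite{B,H}. The examples are built in \S\ref{constr}. Only classical complex analysis is used without proof.

\subsection{Terminology and notation}

We write $\D(z,r)$ for a complex disk and $\D_r=\D(0,r)$. Let
$$
I=[-1.5,1.5],\qquad I^+=[-1.6,1.6],\qquad Q=[-3,3]^2 .
$$
The construction depends on a small number $b_*=e^{\tau_*}>0$, which is chosen last. We put
$$
b=e^\tau,\qquad \tau\in\Delta=\D(\tau_*,2),\qquad \eta=b_*^{1/2}.
$$
The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ depend neither on $b_*$ nor on the renormalization level. The symbol $o(1)$ stands for a quantity tending to $0$ as $b_*\to0$, uniformly in the level and in all other data. Each level has a number $\beta\le b_*$. Constants and powers of $\log(1/\beta)$ are absorbed in factors $\beta^{o(1)}$.

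We also use $\kappa=\beta^\sigma$. The exponents $C$ in the expressions $\kappa^{-C}$ below are absolute. We fix $\sigma>0$ so small that all these expressions are at most $\beta^{-0.001}$.

\section{H\'enon-like maps}\label{HL}

\subsection{Basic definitions}

A \emph{H\'enon-like family of order} $P\ge1$ is a family $F(x,y)=(g(x,y),x)$, where $g=g(x,y;a,\tau)$ is holomorphic on $\D_{100}^2\times\D_{10}\times\Delta$, is real for real arguments, and has the following properties:

\smallskip\noindent
(H1) $|g-x^2-a|\le\eta$;

\smallskip\noindent
(H2) there is a holomorphic function $\phi$ on the same domain such that $|\phi|\le\eta$ and
$$
-\di_yg(z)=b^Pe^{\phi(z)-\phi(Fz)}\quad\text{whenever } z,Fz\in\D_{100}^2 .
$$

\noindent
Thus $F$ multiplies the form $e^\phi\,dx\wedge dy$ by $b^P$. The H\'enon family has order $1$, with $\phi=0$. We put $\beta=b_*^P$, so that $|b|^P=\beta^{1+o(1)}$. On $\D_9^2$ we have
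\begin{equation}\label{gy}
\di_yg=-b^P(1+O(\eta)).
\end{equation}
We write orbits as sequences with $x_{j+1}=g(x_j,x_{j-1})$.

\subsection{The one-dimensional model}

For $a$ near $-2$, the map $g(\cdot,0;a,\tau)$ has a fixed point near $2$, which has a preimage $w(a)$ near $-2$.

\begin{lem}\label{model}
{\rm(i)} There is a holomorphic function $a_M(\tau)=-2+O(\eta)$ such that, for $a-a_M=o(1)$, the critical value of $g(\cdot,0;a,\tau)$ equals $w(a)+(2/3+o(1))(a-a_M)$. If {\rm(H1)} holds with $\eta'<\eta$, then $a_M=-2+O(\eta')$.

{\rm(ii)} Let $f=g(\cdot,0;a_M,\tau)$, and let $c\mapsto w\mapsto q$ be its critical orbit, where $f(q)=q$. Every iterated preimage $z$ of $0$ under $T$ continues to a holomorphic function $z(\tau)=z+O(\eta)$, which is an iterated preimage of $c$ under $f$. The correspondence respects the dynamics. For real $\tau$ it is real and order preserving, and $|z(\tau)-z'(\tau)|\lesssim|z-z'|^{1/2}$.
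\end{lem}

\begin{proof}
For $x^2+a$, the critical value minus $w(a)$ equals $a+(1+\sqrt{1-4a})/2$. This function vanishes at $-2$ with derivative $2/3$. Rouch\'e's theorem and the Cauchy estimates give (i).

For (ii) we use the argument of the $\la$-lemma \cite{MSS}. Replace $g(x,0)$ by $x^2+a+\omega(g(x,0)-x^2-a)$, where $|\omega|<c_0/\eta$ and $c_0$ is a small constant. Define $f_\omega$ as above, so that $f_0=T$ and $f_1=f$. Each $f_\omega$ is a branched double cover of $\D_4$ by a subdomain of $\D_3$, and its critical orbit does not return to the critical point. Hence the iterated preimages of the critical point are simple and pairwise distinct. They are holomorphic functions of $(\omega,\tau)$, bounded by $3$.

The Schwarz lemma in $\omega$ gives $z(\tau)=z+O(\eta)$. Harnack's inequality for $\log(6/|z-z'|)$ gives the H\"older bound. For real $(\omega,\tau)$ the points are real and cannot cross.
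\end{proof}

From now on we assume $|a-a_M|\le\beta^{0.9}$ and put $\eps=|a-a_M|+|b|^P$. Then $g(x,y)-f(x)=O(\eps)$ on $\D_9^2$.

\subsection{Transits}

A \emph{guide} is an $f$-orbit $z_1,\dots,z_p$ in $\D_6$, with $p\lesssim\log(1/\beta)$ or $p=\infty$, such that
$$
|(f^j)'(z_i)|\ge2^j/M\quad\text{for } i+j\le p,\qquad\text{where } 1\le M\le\beta^{-o(1)}.
$$

\begin{lem}\label{transit}
There are a constant $c_1>0$ and a radius $r=\beta^{o(1)}$ with the following property. For $|u|<5$ and $|v-z_p|<r$ there is a unique orbit $x_0=u,x_1,\dots,x_p=v$ with $|x_j-z_j|\le c_1/M$ for $j\ge1$. It depends holomorphically on the data and is real for real data. For $1\le j<p$,
\begin{gather}
|x_j-z_j|\le\beta^{-o(1)}(\eps+|v-z_p|),\label{t1}\\
|\di_ux_j|\le\beta^{j(1-o(1))},\label{t2}\\
\di_vx_1\cdot(f^{p-1})'(z_1)=1+O\big(\beta^{-o(1)}(\eps+|v-z_p|)\big)\in\D(1,1/2).\label{t3}
\end{gather}
If $p=\infty$, there is no $v$, and of these estimates we assert only \eqref{t1}.
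\end{lem}

\begin{proof}
For $y_j=x_j-z_j$, the orbit equation reads $y_{j+1}=f'(z_j)y_j+N_j$ with $N_j=O(|y_j|^2+\eps)$. It is equivalent to
$$
y_j=\frac{y_p}{(f^{p-j})'(z_j)}-\sum_{i=j}^{p-1}\frac{N_i}{(f^{i-j+1})'(z_j)},
$$
where the first term is absent if $p=\infty$. On the ball $\sup|y_j|\le c_1/M$ the right side has Lipschitz constant $O(c_1+M\eps)$. It preserves this ball if $|y_p|$ and $\eps$ are at most a small multiple of $M^{-2}$. The contraction principle gives the orbit and \eqref{t1}.

Variations of the orbit satisfy $\dot x_{j+1}=g_x\dot x_j+g_y\dot x_{j-1}$. Here $g_x=f'(z_j)+O(|y_j|+\eps)$, $|f'(z_j)|\ge2/M$ and $|g_y|\le\beta^{1-o(1)}$. If $\dot x_p=0$, downward induction gives $|\dot x_j|\lesssim M|b|^P|\dot x_{j-1}|$, which is \eqref{t2}. If $\dot x_0=0$, upward induction gives
$$
\dot x_{j+1}/\dot x_j=f'(z_j)\big(1+O(M^2(|y_j|+\eps))\big).
$$
Multiplying these $p-1$ ratios, and shrinking $r$ if needed, we get \eqref{t3}.
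\end{proof}

We call this orbit the \emph{transit} from $u$ to $v$. Bounds on its higher derivatives follow from the Cauchy estimates, at the cost of a factor $\beta^{-o(1)}$. We use them without comment.

\subsection{Passing by the saddle}

Let $\xi(u)$ be the term $x_1$ of the transit with guide $w,q,q,\dots$ Its graph is a piece of the stable manifold of the saddle. The proof of Lemma \ref{transit} also applies with $g(\cdot,0;a,\tau)$ in place of $f$ and $|b|^P$ in place of $\eps$. This gives
\begin{equation}\label{xi}
\xi(u)=w(a)+O(\beta^{1-o(1)}).
\end{equation}

Let $f_\pm^{-1}\approx\pm\sqrt{2+x}$ be the inverse branches of $f$ on $\D(2,3.9)$. The branch $f_+^{-1}$ maps this disk into itself. Put
$$
D_k^0=f_-^{-1}\circ f_+^{-(k-1)}-w,\qquad V=\{0.3<|v-2|<3.8\}.
$$
The function $D^0_k$ is univalent, is decreasing on the real line if $\tau$ is real, and vanishes at $q$. By the Koebe theorem, on $V$ we have
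\begin{equation}\label{koebe}
5^{-k}\lesssim|D_k^0|\asymp|(D_k^0)'|\lesssim3^{-k},\qquad|(D_k^0)''|\lesssim|D_k^0| .
\end{equation}
For $v\in V$ and $k\lesssim\log(1/\beta)$, the $f$-orbit from $z_1=w+D^0_k(v)$ to $z_{k+1}=v$ is a guide with $M=O(1)$. Let $A_k(u,v)$ be the term $x_1$ of the corresponding transit, and let
$$
D_k(u,v)=A_k(u,v)-\xi(u).
$$
By local uniqueness, these functions are holomorphic on $\D_5\times V$.

\begin{lem}\label{saddle}
$D_k(u,v)=D_k^0(v)\big(1+O(\eps\beta^{-o(1)})\big)$.
\end{lem}

\begin{proof}
Let $e_j$ be the difference between the $j$th terms of the two transits. Then
$$
e_0=0,\qquad e_1=D_k,\qquad e_{k+1}=(v-q)(1+O(\eps)).
$$
Moreover $e_{j+1}=\alpha_je_j+O(|b|^P)e_{j-1}$. By \eqref{t1}, the coefficient $\alpha_j$ is within $\eps\beta^{-o(1)}$ of the divided difference of $f$ at the $j$th points of the two guides. That divided difference has modulus at least $2$. So $e_{j+1}/e_j$ agrees with it up to a factor $1+O(\eps\beta^{-o(1)})$. It remains to multiply over $j$.
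\end{proof}

\subsection{Folds}

A point $x\in\D_{1.7}$ has four preimages under $f^2$. They give four guides of length $3$, and hence four transits $(x_{-3},x_{-2},x_{-1},x_0)$ from $x_{-3}=0$ to $x_0=x$. We label them by the pair $s$ of signs of $(x_{-1},x_{-2})$, and write $\Gamma_s(x)=x_{-1}$. The pairs $(+,\pm)$ are called \emph{outer}, and the pairs $(-,\pm)$ are called \emph{inner}.

The function
$$
h_s(x)=g(x,\Gamma_s(x))-\xi(x)=f(x)-w+O(\eps\beta^{-o(1)})
$$
has a single critical point near $c$. Its critical value $d_s$ is the \emph{offset} of the fold. The offset is holomorphic in $(a,\tau)$. By the Cauchy estimates, $|\di_ad_s|\le\beta^{-o(1)}$ for $|a-a_M|\le\beta^{0.9}/2$. A negative offset means that the fold sticks out beyond the stable manifold.

\begin{lem}\label{folds}
Let $S(\tau)=g(c,f_-^{-1}c)-g(c,f_+^{-1}c)$, evaluated at $a=a_M$. Then $S=2\sqrt2\,b^P(1+O(\eta))$. If $\eps\le\beta^{1-o(1)}$, then for any inner pair $s$ and any outer pair $s'$,
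$$
d_{s'}=d_s-S+O(\beta^{2-o(1)}).
$$
Moreover, in this case $d_s=h_s(x)+O(\beta^{2-o(1)})$ for all four pairs whenever $|x-c|\le\beta^{1-o(1)}$.
\end{lem}

\begin{proof}
The formula for $S$ follows by integrating \eqref{gy}. The critical point of $h_s$ is within $\beta^{1-o(1)}$ of $c$, which gives the last assertion. Finally, $\Gamma_s(c)$ and $\Gamma_{s'}(c)$ are within $\beta^{1-o(1)}$ of $f_-^{-1}c$ and $f_+^{-1}c$. Since $\di_yg$ and $\di_a\di_yg$ are $O(\beta^{1-o(1)})$, we get $h_s(c)-h_{s'}(c)=S+O(\beta^{2-o(1)})$.
\end{proof}

\section{Renormalization}\label{ren}

\subsection{Routes}

Let $\zeta=\zeta(\tau)$ be the continuation of a point of $[-1.2,1.2]$ such that $f^m\zeta=c$ and $f^{m-1}\zeta=f_-^{-1}c$. For $k\ge1$ put $D(\tau)=D_k^0(\zeta)$. Consider the $f$-orbit
$$
z_1=w+D,\ \dots,\ z_{k+1}=\zeta,\ \dots,\ z_p=c,\qquad p=k+1+m .
$$
We call it a \emph{route} if $m=o(\log(1/\beta))$ and $D(\tau_0)=\beta^{1+o(1)}$ for some real $\tau_0\in\Delta$. By \eqref{koebe}, $p\asymp k\asymp\log(1/\beta)$. The last signs $s^*$ of a route, those of $(z_{p-1},z_{p-2})$, form an inner pair.

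\begin{lem}\label{route}
A route is a guide for all $\tau\in\Delta$. Moreover,
$$
\log D(\tau)=\log D(\tau_0)+o(P),\qquad |(f^{p-1})'(z_1)|=\beta^{-1+o(1)} .
$$
\end{lem}

\begin{proof}
Let $k+1\le i<l\le p$. The point $z_l$ reaches $c$ in at most $m$ steps, and $|f'|\le7$ on $\D_3$. So its distance to $\{w,q\}$ is $\gtrsim7^{-m}$. On a disk of that radius, the inverse branch of $f^{l-i}$ taking $z_l$ to $z_i$ is defined and has values in $\D_3$. Thus
$$
7^{-m}\lesssim|(f^{l-i})'(z_i)|\le7^m .
$$
Along the first $k$ steps $|f'|\ge2$, except at the last of them, where $|f'|\ge1$. So we can take $M=O(14^m)$.

By Lemma \ref{model}, the $z_j$ are within $O(\eta)$ of points independent of $\tau$. The ratio $(\zeta-q)/D$ is a product of $k$ divided differences of $f$, each of modulus at least $2$. Hence $\log D$ varies by $O(k\eta)=O(P|\tau_*|\eta)=o(P)$. In particular $|D|=\beta^{1+o(1)}$ on $\Delta$. The last formula now follows from \eqref{koebe}.
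\end{proof}

For the transit along a route we write $A(u,v)=x_1$ and $B(u,v)=x_{p-1}$.

\subsection{The renormalized family}

\begin{prop}\label{renorm}
Given a route, there are holomorphic functions $\alpha,t,\la,\mu$ of $(a',\tau)\in\D_{10}\times\Delta$, real for real arguments, such that
\begin{gather*}
\alpha=a_M+O(\beta^{1-o(1)}),\qquad \di_{a'}\alpha=O(\beta^{2-o(1)}),\\
t=c+O(\beta^{1-o(1)}),\qquad|\la|=\beta^{1+o(1)},\qquad\mu=1+o(1),
\end{gather*}
and the following holds for $a=\alpha(a',\tau)$.

{\rm(i)} For $|X|,|Y|,|U|<\beta^{-0.11}$ there is a holomorphic function $G(X,Y,U)$ with $|G-X^2-a'-U|\le\beta^{1/2}$ that solves
\begin{equation}\label{G}
g(x,B(y,x))+\mu\la^2U=A(x,t+\la G),\qquad x=t+\la X,\quad y=t+\la Y .
\end{equation}
Moreover $g(t,B(t,t))-A(t,t)=a'\mu\la^2$.

{\rm(ii)} The maps $F'(X,Y)=(G(X,Y,0),X)$ form a H\'enon-like family of order $pP$. It satisfies {\rm(H1)} with $\beta^{0.9}$ in place of $\eta$.

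{\rm(iii)} For $|X|,|Y|<\beta^{-0.11}$, the map $\Psi(X,Y)=(x,B(y,x))$ satisfies $F^p\circ\Psi=\Psi\circ F'$.
\end{prop}

\begin{proof}
Put $\Phi(x,y,v)=g(x,B(y,x))-A(x,v)$. An orbit that has followed the route from $y$ to $x$ follows it again from $x$ to $v$ exactly when $\Phi=0$. So (iii) is a consequence of (i).

For the moment, let $a$ be free in $\D(a_M,\beta^{0.9})$. By \eqref{gy} and \eqref{t2}, $\di_x\Phi$ differs from $\di_xg(x,0)$ by $O(\beta^{1-o(1)})$. So the equation $\di_x\Phi(t,t,t)=0$ has a unique solution $t=c+O(\eps\beta^{-o(1)})$. At this point let
$$
\mu=\tfrac12\di_x^2\Phi,\qquad\la=\di_vA/\mu,\qquad a'=\Phi/(\mu\la^2).
$$
Then $\mu=1+o(1)$. By \eqref{t3} and Lemma \ref{route}, $|\la|=\beta^{1+o(1)}$.

By Lemma \ref{saddle} and \eqref{xi}, $A(t,t)=w(a)+O(\beta^{1-o(1)})$. Also $g(t,B(t,t))$ is within $\beta^{1-o(1)}$ of the critical value of $g(\cdot,0)$. So Lemma \ref{model} gives
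$$
\Phi(t,t,t)=(2/3+o(1))(a-a_M)+O(\beta^{1-o(1)}).
$$
By Rouch\'e's theorem, each $a'\in\D_{10}$ comes from a unique $a=\alpha(a',\tau)$, and $\alpha-a_M=O(\beta^{1-o(1)})$. By the Cauchy estimates, near this value the $a$-derivatives of $\Phi(t,t,t)$ and $\mu\la^2$ are $2/3+o(1)$ and $o(1)$. This bounds $\di_{a'}\alpha$.

The function $\log\di_vA$ has bounded oscillation by \eqref{t3}, and $|\di_y\Phi|\le\beta^{10}$ by \eqref{t2}. So Taylor's formula gives
\begin{multline*}
\frac{\Phi(t+\la X,\,t+\la Y,\,t+\la W)}{\mu\la^2}\\
=a'+X^2-W+O\big(\beta^{1-o(1)}(1+|X|^3+|XW|+|W|^2)\big).
\end{multline*}
For $|X|,|Y|<\beta^{-0.11}$ and $|W|<3\beta^{-0.22}$ the error is $O(\beta^{0.55})$. We solve \eqref{G} for $W$ by Rouch\'e's theorem and obtain (i). For $|X|,|Y|<100$ and $U=0$ the error is $O(\beta^{1-o(1)})$, which gives (H1).

It remains to check (H2). Let $\Theta(u,v)=e^{\phi(A(u,v),u)}\di_vA(u,v)$. The map $F^{p-1}$ takes $(A,u)$ to $(v,B)$ and multiplies $e^\phi dx\wedge dy$ by $b^{P(p-1)}$. Hence
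\begin{equation}\label{twist}
e^{\phi(v,B(u,v))}\,\di_uB(u,v)=b^{P(p-1)}\,\Theta(u,v).
\end{equation}
Differentiate $\Phi(x,y,v)=0$ with respect to $y$, and use (H2) and \eqref{twist}. We find
$$
\di v/\di y=-b^{pP}\,\Theta(y,x)/\Theta(x,v).
$$
This is (H2) for $F'$, with $\phi'(X,Y)=\log(\Theta(y,x)/\Theta(t,t))$. On $\D_{100}^2$ we have $\phi'=O(\beta^{1-o(1)})$.
\end{proof}

\subsection{Following the Chebyshev map}

Let $\Sigma=T^{-3}\{-2,2\}$. Consider real points $x$ with $\dist(x,\Sigma)\ge\kappa$ and $|x|\le\beta^{-0.04}$.
\begin{itemize}
\item If $|x|<2$, let $j(x)$ be the first $j\ge3$ with $T^jx\in I$.
\item If $|x|>2$, let $j(x)$ be the first $j$ with $|T^jx|\ge\beta^{-0.05}$.
\end{itemize}

\begin{lem}\label{cheb}
These points form $O(\log(1/\beta))$ intervals on each of which $j=j(x)$ is constant. On these intervals:

{\rm(i)} $|(T^j)'|\ge1$ and $|(T^j)''/(T^j)'|\le\kappa^{-C}$. If $|x|>2$, then also $|(T^j)'|\ge\beta^{-0.05}/|x|$.

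{\rm(ii)} For $i\le j$, the $C^2$ norm of $T^i$ is at most $\kappa^{-C}$ if $|x|<2$, and at most $\beta^{-0.1}\kappa^{-C}$ if $|x|>2$.

{\rm(iii)} Let $G$ be holomorphic for $|X|,|Y|<\beta^{-0.11}$, with $|G(X,Y)-T(X)|\le2\beta^{1/2}$. Let $X_i$ be its orbit with $X_0=x$ and $X_{-1}=y$, where $|y|\le\beta^{-0.1}$. Then for $i\le j$, the function $X_i-T^i(x)$ of $(x,y)$ has $C^2$ norm at most $\beta^{1/4}$.
\end{lem}

\begin{proof}
Write $x=2\cos\theta$ or $x=\pm2\cosh\theta$. Then $T^ix=2\cos2^i\theta$ or $2\cosh2^i\theta$ for $i\ge1$. In the first case $8\theta$ is at distance $\gtrsim\kappa$ from $\pi\Z$. In the second case $\theta\gtrsim\sqrt\kappa$ and $2^j\theta\lesssim\log(1/\beta)$. So $2^j\lesssim1/\kappa$ in both cases. The count of intervals, (i) and (ii) follow from these formulas. In particular, in the second case
$$
|(T^j)'(x)|=2^j\,\frac{\sinh2^j\theta}{\sinh\theta}\ge\frac{|T^jx|}{|x|},\qquad |T^jx|\le\beta^{-0.1}.
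$$

Now move $x$ in a complex disk of radius $\kappa^3$. This changes $2^j\theta$ by $o(1)$. So the orbit stays in the domain of $G$, and all products of consecutive factors $|T'|$ along it are at most $\beta^{-0.1}\kappa^{-C}$. Summing the errors made at the $j$ steps, we get by induction $|X_i-T^ix|\le\beta^{0.4}\kappa^{-C}$. The Cauchy estimates give (iii).
\end{proof}

\section{Construction of the examples}\label{constr}

\subsection{Placing the two clusters}

Let $\eps_*=|\tau_*|^{-1/2}$.

\begin{prop}\label{tune}
Consider a H\'enon-like family and an interval $\Lambda\subset[\tau_*-1,\tau_*+1]$ of length at least $\beta^{\eps_*}$. There are a route and an interval $\Lambda'\subset\Lambda$ of length $\beta^3$ such that, for $\tau\in\Lambda'$ and $a=\alpha(-2,\tau)$,
$$
-3\beta^{2.5}\le\min_{s\ \mathrm{outer}}d_s\le-2\beta^{2.5},\qquad d_s=\beta^{1+o(1)}\ \text{ for inner } s .
$$
\end{prop}

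\begin{proof}
Write $\Lambda=[\tau_0-r,\tau_0+r]$. At $\tau=\tau_0$, the intervals $D_k^0([f(1),1])$ tile a one-sided neighborhood of $0$. Choose $k$ and $v\in[f(1),1]$ with $D^0_k(v)=S(\tau_0)$.

The set $T^{-(m-1)}(-\sqrt2)$ is $O(2^{-m})$-dense in $[-2,2]$. By Lemma \ref{model}, its continuation has a point $\zeta$ within $O(2^{-m/2})$ of $v$. So by \eqref{koebe} we can arrange that
$$
|\log(S/D)(\tau_0)|\le r/10,\qquad m\lesssim1+\log(1/r)=o(\log(1/\beta)).
$$
This defines a route. By Lemmas \ref{folds} and \ref{route} and the Cauchy estimates, $\log(S/D)$ has derivative $P(1+o(1))$ on $\Lambda$. Hence $D-S\ge\beta^{1+o(1)}$ at the left end of $\Lambda$, and $D-S\le-\beta^{1+o(1)}$ at the right end.

Let $a=\alpha(-2,\tau)$ and let $s$ be inner. Both $\Gamma_s(t)$ and $B(t,t)$ are within $\beta^{1-o(1)}$ of $f_-^{-1}(t)$. So Proposition \ref{renorm}(i) gives
$$
h_s(t)=A(t,t)-\xi(t)+O(\beta^{2-o(1)}).
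$$
By \eqref{t1}, the transit along the route from $t$ to $t$ has $x_{k+1}=\zeta+O(\beta^{1-o(1)})$. So Lemma \ref{saddle} gives $A(t,t)-\xi(t)=D+O(\beta^{2-o(1)})$. By Lemma \ref{folds},
$$
d_s=D+O(\beta^{2-o(1)})\ \ (s\text{ inner}),\qquad d_s=D-S+O(\beta^{2-o(1)})\ \ (s\text{ outer}).
$$
Thus the smaller outer offset passes from a positive value to a value below $-\beta^{1+o(1)}$ along $\Lambda$. It is $1$-Lipschitz there, because each $d_s(\alpha(-2,\tau),\tau)$ is holomorphic and $o(1)$ on $\Delta$. Take $\Lambda'$ centered at a point where it equals $-2.5\beta^{2.5}$.
\end{proof}

The renormalized family has $\beta'=\beta^p$ with $p\gtrsim|\tau_*|$. So $\beta^3\ge3(\beta')^{\eps_*}$, and the proposition applies to this family on either outer third of $\Lambda'$. We start from the H\'enon family and $[\tau_*-1,\tau_*+1]$ and repeat. We obtain families $F_n$, numbers $\beta_{n+1}=\beta_n^{p_n}$, maps $\alpha_n$ and $\Psi_n$, and nested compact intervals. Let $\tau$ be their common point. The choices of thirds give uncountably many values of $\tau$.

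Each $\alpha_n(\cdot,\tau)$ maps $[-3,-1]$ into itself. By compactness there are real $a_n$ with $a_n=\alpha_n(a_{n+1},\tau)$ for all $n$. Our map is
$$
H=F_0=H_{a_0,b},\qquad b=e^\tau .
$$
From now on $F_n$ denotes the single map with parameters $(a_n,\tau)$.

By Proposition \ref{renorm}(ii) and Lemma \ref{model}, $a_{n+1}=-2+O(\beta_n^{0.9})$. So replacing $\alpha_n(-2,\tau)$ by $a_n$ changes the offsets of level $n$ by $O(\beta_n^{2.8})$. At every level we also have $\eps\le\beta^{1-o(1)}$.

\subsection{The attractor}

For $0\le j<p_n$ let $\Psi_{n,j}=F_n^j\circ\Psi_n$. Its two components are terms of a transit along the route, whose endpoints depend on $(X,Y)$ with derivative $O(\la)$. So $\Psi_{n,j}$ maps $Q$ into $Q$, with Lipschitz constant $o(1)$. It is injective by \eqref{gy} and \eqref{twist}.

The sets $\Psi_{n,j}(Q)$, $0\le j<p_n$, are pairwise disjoint. Indeed, if the $i$th and the $j$th meet and $i<j$, apply $F_n^{p_n-j}$ to a common point. We find that an interior term of a transit is within $\beta_n^{0.9}$ of $c$. This is impossible, since the interior points of a guide are at distance $\gtrsim1/M$ from $c$.

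Hence
$$
\AAA=\bigcap_n\AAA_n,\qquad\AAA_n=\bigcup_{j_0,\dots,j_n}\Psi_{0,j_0}\circ\dots\circ\Psi_{n,j_n}(Q),
$$
is a Cantor set coded by the sequences $(j_n)$. We have
$$
F_n\circ\Psi_{n,j}=\Psi_{n,j+1}\quad(j<p_n-1),\qquad F_n\circ\Psi_{n,p_n-1}=\Psi_{n,0}\circ F_{n+1}.
$$
So $H$ acts on $\AAA$ by adding $1$ with carry. In particular $\AAA$ is minimal.

We regard a point $z$ of level $n$ as the point $\Psi_0\circ\dots\circ\Psi_{n-1}(z)$ of the plane. If its $F_n$-orbit stays in $Q$ and $n\ge1$, then its $H$-orbit stays in $\AAA_{n-1}$.

\subsection{Admissible curves}

We now work at a single level and drop the index $n$. An \emph{admissible curve} is a $C^2$ family of orbit segments $(x_{-3},x_{-2},x_{-1},x_0)$ in $[-3,3]$ such that
\begin{itemize}
\item the parameter is $x=x_0$, and it ranges over a subinterval of $I^+$;
\item the first two derivatives of $x_{-3}$ are bounded by $\beta^{-0.01}$.
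\end{itemize}
We identify the curve with the graph of $\gamma(x)=x_{-1}$. Its \emph{length} is that of the parameter interval.

Each segment is a transit along one of the four guides of length $3$, so the curve has a pair of signs $s$. By \eqref{t2},
\begin{equation}\label{close}
\|\gamma-\Gamma_s\|_{C^2}\le\beta^{1.9},
\end{equation}
and $x_{-2}$ is bounded in $C^2$. Extend $\gamma$ to $I^+$, keeping \eqref{close} up to a constant factor. On $[-1/2,1/2]$ the function
$$
h(x)=g(x,\gamma(x))-\xi(x)
$$
has $h''=2+o(1)$. It has a minimum $d=d_s+O(\beta^{2.8})$, attained at a point $x_\gamma=c+O(\beta^{1-o(1)})$. By Proposition \ref{tune} and Lemma \ref{folds},
\begin{equation}\label{offsets}
-4\beta^{2.5}\le d\le\beta^{1.9}\ \ (s\text{ outer}),\qquad d=\beta^{1+o(1)}\ \ (s\text{ inner}).
\end{equation}
For one of the outer pairs, which we call $s^\dagger$, we always have $d\le-\beta^{2.5}$.

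For bounded $i$, the term $x_i$ of the orbit is $o(1)$-close to $T^i(x)$ in $C^2$. This yields:

\begin{lem}\label{cover}
For every $\de>0$ there are $N\ge3$ and $c_2>0$ with the following property, for $b_*$ small. Given a pair $s$, any admissible curve of length at least $\de$ has a subarc that $F^N$ maps, with bounded derivative, onto an admissible curve over $[-1,1]$ with signs $s$. On this subarc $|x_i|\ge c_2$ for $0\le i<N$.
\end{lem}

\begin{proof}
In the coordinate $\theta=\arccos(x/2)$, the map $T$ is the full tent map. So for large $N$, every interval of length $\de$ contains the image of $I^+$ under a branch of $T^{-N}$ with the prescribed last two signs. The intermediate images avoid $0$. These properties persist under small $C^2$ perturbations.
\end{proof}

\subsection{The induced map}

Below, $\|\cdot\|$ refers to the metric $|dx|/\sqrt{4-x^2}$, which is comparable to the Euclidean metric on $I^+$. If an iterate maps an arc onto a curve, $\Pi$ denotes the resulting map between their parameter intervals.

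\begin{lem}\label{step}
There is a constant $\de_1>0$ with the following property. Every admissible curve of length at most $\de_1$ splits into a \emph{lost set}, finitely many \emph{cells} and finitely many \emph{landing arcs}, such that:

{\rm(i)} An iterate of $F$ maps each cell onto an admissible curve. We have
$$
\sum_{\mathrm{cells}}\sup\|\Pi'\|^{-1}\le2/3,
$$
and $\log|\Pi'|$ is $(\sigma/2)$-H\"older on each cell, with a uniform constant.

{\rm(ii)} An iterate of $F$ maps each landing arc onto the $\Psi$-image of an admissible curve of the next level, of length at most $\de_1$. The sum of $\sup|\Pi'|^{-1}$ over these arcs is at most $|\la|\kappa^{-2}$.

{\rm(iii)} The lost set has length $O(|\la|\sqrt\kappa)$. The lost set and the landing arcs lie in an interval of length $\beta^{0.99-o(1)}$, within $\beta^{0.9}$ of $c$.

{\rm(iv)} If the curve has signs $s^*$, no point with $|x-t|\le|\la|$ lies in a cell.

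{\rm(v)} The orbits in {\rm(i)} and {\rm(ii)} stay in $Q$. For a point of a cell with $|x-c|\ge\beta^{0.9}$, the terms $x_i$ strictly between the start and the end of the step satisfy $|x_i|\ge1/2$.
\end{lem}

\begin{proof}
We will choose a small constant $\de_0$, and then $\de_1<\de_0$. To control distortion, we use the following remark:
\begin{equation}\label{holder}
\begin{gathered}
\text{if $|\Pi''/\Pi'|\le L$ on an interval of length at most $L^{-1-\sigma}$, where $L\ge1$,}\\
\text{then $\log|\Pi'|$ is $(\sigma/2)$-H\"older there with constant $1$.}
\end{gathered}
\end{equation}

\smallskip\noindent
\emph{Step 1: curves that miss $(-\de_0,\de_0)$.}
The whole curve is one cell. Apply $F^j$, where $j\ge1$ is the first time at which the $T$-orbit of the midpoint is in $I$. This time is bounded in terms of $\de_0$, and $T^j$ multiplies our metric by $2^j$. So if $\de_1$ is small, the image lies over $I^+$ and $\|\Pi'\|\ge1.9$. The map $\Pi$ and the new term $x_{-3}$ are bounded in $C^2$, and (v) is clear.

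In the remaining steps, the curve lies over $(-2\de_0,2\de_0)$. Put $\rho=|x-x_\gamma|$. If the curve is outer, declare the points with $\rho<\beta^{1.2}$ lost. If it is inner, call the interval $|x-t|\le|\la|\beta^{-0.01}$ the \emph{window}, and set it aside for Step 3.

\smallskip\noindent
\emph{Step 2: passing by the saddle.}
At all other points, \eqref{offsets} gives
\begin{equation}\label{hrho}
h\asymp\rho^2+d^+,\qquad|h'|\asymp\rho\ge\beta^{1.2},\qquad d^+/\rho\le\beta^{0.01-o(1)},
\end{equation}
where $d^+=\max(d,0)$. Choose $k$ with $h(x)\in D^0_k((f(1),1])$. Then $4\le k\lesssim\log(1/\beta)$ if $\de_0$ is small.

By Lemma \ref{saddle}, the equation $h(x)=D_k(x,v)$ has a solution $v=\Pi(x)$ within $o(1)$ of $[f(1),1]$. The equation says that $x_1=A_k(x,v)$. So the orbit of $x$ is the transit from $x$ to $v$, which gives (v).

By Lemma \ref{saddle} and \eqref{koebe}, we have $|\di_vD_k|\asymp h$ and $|\di_uD_k|\le h\beta^{1-o(1)}=o(\rho)$. All the second derivatives of $D_k$ are $O(h)$. Implicit differentiation gives
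$$
|\Pi'|\asymp\rho/h,\qquad|\Pi''/\Pi'|\lesssim1/\rho+\rho/h\lesssim1/\rho .
$$
In a dyadic range of $\rho$, the integer $k$ takes $O(1)$ values. So we can cut such a range into $O(\rho^{-\sigma})$ cells on which $k$ is constant and \eqref{holder} applies. By \eqref{hrho}, the total contribution to the sum in (i) is
$$
\lesssim\sum_{\rho\ \mathrm{dyadic}}\rho^{-\sigma}(\rho+d^+/\rho)\lesssim\de_0^{1-\sigma}+o(1),
$$
with a constant independent of $\de_0$. We fix $\de_0$ so that this is less than $1/2$.

The new term $x_{-3}$ is $x_{k-2}(\Pi^{-1}(v),v)$. The $C^2$ norm of $\Pi^{-1}$ is $O(\beta^{-1.2})$, and $|\di_ux_{k-2}|\le\beta^{2-o(1)}$. So the image of each cell is admissible.

\smallskip\noindent
\emph{Step 3: the window.}
Write $x=t+\la X$, so that $|X|\le\beta^{-0.01}$. Define $U(X)$ by
$$
\mu\la^2U=g(x,\gamma(x))-g(x,B(t,x)).
$$
Both $\gamma$ and $B(t,\cdot)$ are $\beta^{1-o(1)}$-close to $f_-^{-1}$ in $C^2$. Hence $|U|\le\beta^{-o(1)}$ and $|U'|,|U''|\le\beta^{1-o(1)}$. The graph of $B(t,\cdot)$ over the window is an admissible curve with signs $s^*$. So if $\gamma$ also has signs $s^*$, then $U=O(\beta^{0.8})$ by \eqref{close}.

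By \eqref{G}, the map $F^p$ takes our point to $\Psi(W,X)$, where
$$
W=G(X,0,U(X))=X^2-2+U(0)+O(\beta^{0.4})\quad\text{in } C^2 .
$$
Declare the point lost if $|X|<\kappa$ or $\dist(W,\Sigma)<\kappa$. These points have total length $O(\sqrt\kappa)$ in the coordinate $X$. At the other points, $|W'|\asymp|X|\ge\kappa$. We apply $j=j(W)$ iterates of the renormalized map to $(W,X)$, and use Lemma \ref{cheb}. There are $O(\log(1/\beta))$ intervals on which $W$ is monotone and $j$ is constant.

Suppose that $|W|<2$. The image of such an interval lies over $I^+$. Its term $x_{-3}$ has $C^2$ norm at most $\kappa^{-C}\le(\beta')^{-0.01}$. So it is admissible at the next level. Cut it into boundedly many curves of length at most $\de_1$, and let their preimages be landing arcs. On them $|\Pi'|\gtrsim\kappa/|\la|$, which gives (ii).

Suppose that $|W|>2$. The first coordinate $X'$ of the image satisfies $|X'|\le2\beta^{-0.1}$. Put $\Pi(x)=t+\la X'$. Since $|W|\lesssim X^2+\beta^{-o(1)}$, Lemma \ref{cheb} gives
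$$
|\Pi'|\gtrsim\beta^{-0.05}\,|X|/|W|\ge\beta^{-0.038},\qquad|\Pi''/\Pi'|\le\beta^{-0.01}\kappa^{-C}/|\la| .
$$
So \eqref{holder} applies after cutting the window into at most $\beta^{-0.02}\kappa^{-C}$ cells. Their contribution to the sum in (i) is $o(1)$.

The image of such a cell consists of the endpoints of transits along the route, from $u=u(v)$ to $v$. Here $\|u\|_{C^2}\le\beta^{-10}$, by Lemma \ref{cheb}. By \eqref{t2}, the term $x_{p-3}(u(v),v)$ has $C^2$ norm at most $\beta^{-o(1)}$. So the image is admissible at the present level.

All the orbits in this step are concatenations of transits along the route, so they stay in $Q$. Property (iii) follows from the definitions, since $\beta^{1.2}=o(|\la|\sqrt\kappa)$. If the signs are $s^*$ and $|X|\le1$, then $-2-\kappa<W<0$. So the point is lost or lands, which is (iv).
\end{proof}

\subsection{Landing probability}

We iterate Lemma \ref{step}. Start with an admissible curve of length at most $\de_1$; it is the only piece of generation $0$. The pieces of generation $k+1$ are the images of the cells of the pieces of generation $k$. If such an image is longer than $\de_1$, we \emph{chop} it into pieces of length between $\de_1/2$ and $\de_1$.

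Push forward the $\|\cdot\|$-length of the initial curve. Let $m_k$ be the total mass of the pieces of generation $k$. Let $Z_k$ be the sum, over these pieces, of the supremum of the density. Thus $Z_0=1$.

Each step expands by at least $3/2$ and has H\"older distortion. So on each piece the ratio of any two values of the density is uniformly bounded. In particular, on a piece obtained by chopping, the density is bounded by a constant times the mass. By Lemma \ref{step}(i),
\begin{equation}\label{growth}
Z_{k+1}\le\tfrac23Z_k+C_1m_k ,
\end{equation}
and the last term is absent if nothing is chopped.

\begin{prop}\label{landing}
Consider an admissible curve of length at most $\de_1$. Outside a set of length $O(\sqrt\kappa)$, it is a countable disjoint union of arcs with the following properties. An iterate of $F$ maps each arc, through $Q$, onto the $\Psi$-image of an admissible curve of the next level, of length at most $\de_1$. The corresponding maps satisfy
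$$
|\Pi_i'|\ge2,\qquad\sum_i\sup|\Pi_i'|^{-1}\le\beta^{-1}.
$$
\end{prop}

\begin{proof}
Let $\mathbf m$ and $\mathbf Z$ be the sums of the $m_k$ and of the $Z_k$ over $k\le k_0$. By \eqref{growth}, $\mathbf Z\le3+3C_1\mathbf m$. Fix $\de_2\le\de_1/2$, and call a piece \emph{long} if its length is at least $\de_2$. The other pieces of generation $k$ have total mass $O(\de_2Z_k)$. So if $\de_2$ is small, the long pieces of the generations $k\le k_0$ have total mass at least $\mathbf m/2-1$.

Apply Lemma \ref{cover} to a long piece, with $\de=\de_2$ and $s=s^*$. The points of the resulting subarc with $|x_N-t|\le|\la|$ carry a proportion $\gtrsim|\la|$ of the mass of the piece.

Such a point has $|x_i|\ge c_2$ for $i<N$. By Lemma \ref{step}(iii) and (v), it belongs to a cell at each step before time $N$, and no step jumps over time $N$. So at time $N$ it lies on a piece with signs $s^*$. By Lemma \ref{step}(iv), it is then lost or lands. This takes at most $N+1$ generations. Therefore
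$$
|\la|\,(\mathbf m/2-1)\lesssim\sum_{k\le k_0}(m_k-m_{k+N+1})\le(N+1)\,m_0 .
$$
Letting $k_0\to\infty$, we conclude that
$$
\sum_km_k\lesssim1/|\la|,\qquad\sum_kZ_k\lesssim1/|\la| .
$$
In particular $m_k\to0$, so almost every point is eventually lost or lands. By Lemma \ref{step}(iii), the total lost mass is $\lesssim|\la|\sqrt\kappa\sum Z_k\lesssim\sqrt\kappa$.

The required arcs are the pullbacks of the landing arcs of all generations. By Lemma \ref{step}(ii), each of them has $|\Pi_i'|\gtrsim\kappa^2/|\la|$, and
$$
\sum_i\sup|\Pi_i'|^{-1}\lesssim|\la|\kappa^{-2}\sum_kZ_k\lesssim\kappa^{-2}. \qedhere
$$
\end{proof}

\subsection{Escaping points}

\begin{prop}\label{escape}
Every admissible curve of level $n$ and of length at least $\beta_n^{0.98}$ contains a point whose $H$-orbit tends to infinity.
\end{prop}

\begin{proof}
We may assume that the length is at most $\de_1$. Suppose that nothing is ever chopped. Then $Z_k\le(2/3)^k$ and $m_k\to0$. By Lemma \ref{step}(iii), the total mass that is lost or lands is at most $\beta^{0.99-o(1)}$. This is less than $m_0$, a contradiction.

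So some piece has length at least $\de_1/2$. By Lemma \ref{cover}, a subarc of the initial curve is then mapped onto an admissible curve over $[-1,1]$ with signs $s^\dagger$. On that curve $\min h\le-\beta^{2.5}$.

Choose $k\lesssim\log(1/\beta)$ with $D_k^0([3,4])\subset(-\beta^{2.5}/4,0)$. Consider the arc to the right of $x_\gamma$ on which $-\beta^{2.5}/2\le h\le0$. On it $h'\gtrsim\beta^{1.25}$, while $D_k$ and its derivatives are $O(\beta^{2.5})$. So the equation $h(x)=D_k(x,v)$ defines $x$ as a function of $v\in[3,4]$, bounded in $C^2$. Thus $F^{k+1}$ maps a subarc onto a graph over $[3,4]$, bounded in $C^2$, on which $|y|\le3$.

If $n=0$, all points of this graph escape. If $n\ge1$, apply Lemma \ref{cheb} to the graph, with $\beta=\beta_{n-1}$. There is an interval of length $\beta_{n-1}^{o(1)}$ in $[3,4]$ on which $j$ is constant. Its image under $F_n^j$ has length at least $\beta_{n-1}^{-0.04}$. As at the end of Step 3 above, $\Psi_{n-1}$ takes this image to an admissible curve of level $n-1$. The length of that curve exceeds $\beta_{n-1}^{0.98}$, so induction on $n$ completes the proof.
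\end{proof}

\subsection{Positive area}

\begin{proof}[Proof of Theorem \ref{main}]
The parameters $(a_0,b)$ tend to $(-2,0)$ as $b_*\to0$. Fix $y\in[-1,1]$ and consider the segment $[-1,1]\times\{y\}$. Lemma \ref{cheb} applies to $H$ itself, with $\beta=\beta_0$. So outside a set of length $O(\beta_0^\sigma)$, the segment splits into $O(\log(1/\beta_0))$ arcs that are mapped, with $|\Pi'|\ge1/2$, onto admissible curves of level $0$ and of length at most $\de_1$.

Now proceed by induction. Given the curves of level $n$, discard those shorter than $\beta_n^{0.98}$. Apply Proposition \ref{landing} to the others, to obtain the curves of level $n+1$.

Let $Y_n$ be the sum of $\sup|\Pi'|^{-1}$ over the maps from arcs of the initial segment to the curves of level $n$. Then $Y_0\lesssim\log(1/\beta_0)$ and $Y_{n+1}\le\beta_n^{-1}Y_n$. Since $\beta_{n+1}=\beta_n^{p_n}$ with $p_n\gtrsim|\tau_*|$, we get $Y_n\le\beta_n^{-o(1)}$. Hence the total length removed from the segment is at most a constant times
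$$
\beta_0^\sigma+\sum_{n\ge0}Y_n\big(\beta_n^{0.98}+\beta_n^{\sigma/2}\big)=o(1).
$$

Let $z$ be a point that is never removed. For each $n$, once its orbit has reached a curve of level $n$, it stays in $Q$ at that level. So $z\in K$ and $\omega(z)\subset\bigcap\AAA_n=\AAA$. By minimality, $\omega(z)=\AAA$.

Moreover, $z$ lies in an arc of the segment that is mapped onto an admissible curve of level $n$ and of length at least $\beta_n^{0.98}$. This arc has length $O(2^{-n})$, and by Proposition \ref{escape} it contains an escaping point. So $z\in J$. Since $J$ is closed and invariant, also $\AAA\subset J$.

Thus the Borel set $\{z\in J:\omega(z)=\AAA\}$ meets each horizontal segment of $[-1,1]^2$ in a set of length $2-o(1)$. Fubini's theorem completes the proof.
\end{proof}

\section{Appendix: Further comments and open problems}

\subsection{The remaining orbits}
The proof gives no information on the points declared lost. Can the parameters be chosen so that $K$ has empty interior? Then $K=J$, and the whole basin of $\AAA$ would be nowhere dense. This seems to require a parameter exclusion in the style of \cite{BeC}, carried out on all levels at once.

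\subsection{Combinatorics}
The periods $p_n$ in our examples grow very fast. This is forced by the method, since the inner cluster of level $n$ needs about $\log(1/\beta_n)$ iterates to leave the saddle. We do not know whether a real H\'enon map has a counterpart of the examples of \cite{AL} with bounded combinatorics.

\end{document}
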